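\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\g}{\mathfrak g}
\newcommand{\oa}{{\bar 0}}
\newcommand{\ob}{{\bar 1}}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}
\newcommand{\bm}{\mathbf m}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ch}{ch}
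\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Finite $W$-algebras and primitive ideals of queer Lie superalgebras]{Simple Modules of Finite $W$-Algebras and Primitive Ideals of Queer Lie Superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U(\mf q(n),E)$ be the finite $W$-superalgebra of an odd nilpotent element $E$ of the queer Lie superalgebra. We parametrize all simple objects in its category $\mc O$ and express the composition multiplicities of all its Verma modules through the BGG category of $\mf q(n)$. This removes the integrality and regularity hypotheses from the multiplicity theorem of Chen and Cheng. For every $E$ we then classify the finite-dimensional simple $U(\mf q(n),E)$-modules by tableaux of types $A$, $B$ and $C$. The proof includes a classification of the primitive ideals of $U(\mf q(n))$ and a formula for their associated varieties.
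\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Brundan, Goodwin and Kleshchev \cite{BGK08} introduced a category $\mc O$ for finite $W$-algebras. For $\mf{gl}(n)$ it is well understood. Losev \cite{Los12} identified it with the Whittaker category studied by McDowell and Mili\v ci\'c--Soergel \cite{MS97}, whose decomposition numbers had been found by Backelin \cite{B97}. Its finite-dimensional simple objects are classified by tableaux \cite{BK08}, in agreement with Joseph's classification of primitive ideals.

For $\g=\mf q(n)$, Chen and Cheng \cite[Theorem 25]{CC25} proved the analogue of Losev's equivalence. Suppose that $E$ is principal in the Levi subalgebra $\mf l$ defined by a cocharacter $\theta$. Their theorem identifies the Whittaker category $\mc N(\zeta)$ with the finite-length objects of the category $\mc O(\theta,E)$ of $U(\g,E)$-modules. It also computes the composition multiplicities of those Verma modules whose highest weight lies in a certain set $\Lambda(\nu)$. Such weights are integral on $[\mf l_\oa,\mf l_\oa]$, a restriction inherited from \cite[Theorem 33]{CC23}. So for $E\ne0$ a generic Verma module is not covered. The theorem also leaves open whether every object of $\mc O(\theta,E)$ has finite length, and which simple objects are finite dimensional.

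To our knowledge the last question had been answered only for $E=0$, by Penkov \cite{Pe86}, and for principal $E$, by Poletaeva and Serganova \cite{PS21}. The primitive ideals of $U(\mf q(n))$ had been classified for $n=2$ by Mazorchuk \cite{Maz10}, and for regular strongly typical weights and generic weights by Coulembier and Mazorchuk \cite{CM16}. For basic Lie superalgebras, related results on finite-dimensional modules, characters and Gelfand--Kirillov dimensions are in \cite{X21,LP26,CW26,Ji26}.

\subsection{The goal}
We answer these questions for all $E$ and all weights. The main result is Theorem \ref{thm:main}.

\subsubsection{Verma modules}
We show that $\mc O(\theta,E)$ itself is equivalent to $\mc N(\zeta)$. Its simple objects $\mc L(\la)$ and its Verma modules $\mc M(\la)$ are indexed, without omission or repetition, by an explicit set $\Lambda_\bm\subseteq\C^n$, and
\[ [\mc M(\la):\mc L(\mu)]=[M^{\mf p}(\la):L(\mu)]\qquad\text{for all }\la,\mu\in\Lambda_\bm . \]
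The right-hand side is a multiplicity in a parabolic Verma module of $\mf q(n)$. Corollary \ref{cor:theta} extends the formula to every $\theta$, so $E$ need not be principal in $\mf l$.

\subsubsection{Primitive ideals and finite-dimensional modules}
To a weight $\la\in\C^n$ we attach a tuple of tableaux $P(\la)$ and a partition $\sh(\la)$ of $n$. The integer entries of $\la$ are inserted by Lecouvey's algorithm of type $B_\infty$, the half-integer entries by that of type $C_\infty$, and the others by Schensted's algorithm. Theorem \ref{thm:prim} states that
\[ \Ann L(\la)=\Ann L(\mu)\iff P(\la)=P(\mu), \]
and that the associated variety of $\Ann L(\la)$ is the closure of the nilpotent orbit of Jordan type $\sh(\la)$. We deduce that $\mc L(\la)$ is finite dimensional exactly when $\sh(\la)$ is the Jordan type of $E$. The finite-dimensional simple $U(\g,E)$-modules are then in bijection with the tuples of tableaux of that shape.

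\subsubsection{What is not proved}
As in \cite{CC25}, multiplicities are reduced to those of the BGG category of $\mf q(n)$, which is the case $E=0$. These are known when no entry of the weight is an integer \cite{Ch16,BD17,BD19}. We do not compute them in the remaining blocks. Nor do we describe the strict inclusions between primitive ideals.

\subsection{Organization}
Section \ref{sec:pre} collects the combinatorics and the facts about $\mf{gl}(n)$ that we need. Section \ref{sec:wh} treats Whittaker modules, and Section \ref{sec:prim} treats primitive ideals. These two sections are independent of each other. They are combined in Section \ref{sec:W}, which is the only place where results of \cite{CC25} are used.

\section{Preliminaries}\label{sec:pre}

\subsection{The queer Lie superalgebra}
Let $\g=\mf q(n)=\mf n^-\oplus\mf h\oplus\mf n$ be the standard triangular decomposition. Write $e_{ij}$ and $\bar e_{ij}$ for the even and odd matrix units, and put $U=U(\g)$ and $U_0=U(\g_\oa)$, where $\g_\oa=\mf{gl}(n)$. Restriction to and induction from $\g_\oa$ are denoted by $\Res$ and $\Ind$. Modules and ideals are $\Z_2$-graded. We do not distinguish a module from its parity shift, either in classifications or in multiplicities.

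A weight $\la\in\C^n$ is regarded as a word $\la_1\cdots\la_n$. Let $L(\la)$ be the simple module of highest weight $\la$ in the BGG category $\mc O$, and put $J(\la)=\Ann_UL(\la)$. For a standard parabolic subalgebra $\mf p=\mf l\oplus\mf u$ and an $\mf l$-module $V$, put $M^{\mf p}(V)=U\otimes_{U(\mf p)}V$. We abbreviate $M^{\mf p}(\la)=M^{\mf p}(L_{\mf l}(\la))$.

Write $a\succ b$ if $a-b\in\Z_{>0}$ or $a=b=0$. The \emph{descents} of $\la$ form the set $\Des(\la)=\{i\mid\la_i\succ\la_{i+1}\}$. By Penkov's criterion for $\mf q(2)$ \cite{Pe86}, the element $e_{i+1,i}$ acts locally nilpotently on $L(\la)$ if $i\in\Des(\la)$, and injectively otherwise.

For $\g_\oa$ we use shifted labels: $M_0(\eta)$ and $L_0(\eta)$ are the Verma module and the simple module of highest weight $\eta+(0,1,\dots,n-1)$. The same dichotomy holds for $L_0(\eta)$, with $\Des_0(\eta)=\{i\mid\eta_i-\eta_{i+1}\in\Z_{>0}\}$ in place of $\Des(\la)$.

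\subsection{Words and tableaux}\label{sec:words}
A \emph{coset} is an element of $\C/\Z$. We fix a total order on the cosets. A word is \emph{sorted} if the cosets of its letters weakly increase. The subword of $\la$ formed by the letters in the coset $c$ is denoted by $\la^c$.

The star action of Gorelik and Grantcharov \cite{GG14} is the involution $s_i*$ which replaces the letters $(a,b)$ in positions $i,i+1$ by
\[ (b,a)\ \text{ if }a+b\neq0,\qquad (b-1,a+1)\ \text{ if }a+b=0 . \]

Let $\equiv$ be the congruence on words in a single coset $c$ generated by the following relations, in which all letters lie in $c$:
\begin{enumerate}
\item[(K1)] $(y,x,z)\equiv(y,z,x)$ if $y\succ x$, $y\not\succ z$ and $x+z\ne0$;
\item[(K2)] $(x,z,y)\equiv(z,x,y)$ if $z\succ y$, $x\not\succ y$ and $x+z\ne0$;
\item[(K3)] $(y,a,-a)\equiv(y,-a-1,a+1)$ and $(a,-a,y)\equiv(-a-1,a+1,y)$ if $a>0$ and $-a\le y\le a$;
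\item[(K4)] $(0,-1,1)\equiv(-1,1,0)$.
\end{enumerate}
If $c\ne-c$, these are Knuth's relations, and a \emph{$c$-tableau} is a semistandard tableau with entries in $c$. For $c=\Z$ and $c=\frac12+\Z$, they are Lecouvey's plactic relations of types $B_\infty$ and $C_\infty$, with his alphabets relabelled in decreasing order. In these two cases a \emph{$c$-tableau} is a Kashiwara--Nakashima tableau of the corresponding type.

\begin{thm}[Schensted, Knuth, Lecouvey \cite{Le02,Le03,Le09}]\label{thm:RS}
There is an insertion bijection $w\mapsto(P(w),Q(w))$ from words of length $r$ in $c$ to pairs consisting of a $c$-tableau and a standard tableau of the same shape with $r$ boxes. One has $P(w)=P(w')$ if and only if $w\equiv w'$. Moreover, $i\in\Des(w)$ if and only if $i+1$ lies in a lower row of $Q(w)$ than $i$.
\end{thm}

In types $B_\infty$ and $C_\infty$, the last assertion reduces to the classical one. Indeed, $\Des(w)$ and $Q(w)$ are constant on the connected components of the crystal of words, and each component contains a word in positive letters.

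A sequence $\bm=(m_1,\dots,m_k)$ of non-negative integers with sum $r$ cuts a word of length $r$ into consecutive \emph{segments}. The word is \emph{$\bm$-free} if no two adjacent letters in a segment form a descent. It is \emph{$\bm$-finite} if all such pairs do. Let $\le$ be the dominance order on partitions and $\pi^t$ the transpose of $\pi$. Counting standard tableaux by their descents gives the following for a $c$-tableau $T$ of shape $\pi$.
\begin{enumerate}
\item[(T1)] The number of $\bm$-free words $w$ with $P(w)=T$ is the Kostka number $K_{\pi\bm}$. In particular exactly one such word is $\pi$-free. Every $\pi$-free word has shape $\ge\pi$.
\item[(T2)] Some word $w$ with $P(w)=T$ is $\pi^t$-finite. Every $\pi^t$-finite word has shape $\le\pi$.
\end{enumerate}
We write $P_0$ for ordinary Schensted insertion, which makes sense in every coset. It satisfies (T1) and (T2) with respect to $\Des_0$.

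Now let $\la\in\C^n$ be arbitrary. Apply $s_i*$ at the first position where the cosets are out of order, and repeat until a sorted word $\tilde\la$ is reached. Define
\[ P(\la)=\big(P(\tilde\la^c)\big)_{c\in\C/\Z},\qquad \sh(\la)=\sum_c\sh P(\tilde\la^c), \]
where partitions are added row by row. A family of $c$-tableaux with $n$ boxes in total will be called a \emph{multitableau}. Its \emph{shape} is the sum of the shapes of its members.

\subsection{Associated varieties}
For an ideal $J$ of $U$ or $U_0$, let $\mc V(J)$ be the associated variety of $J\cap U_0$. Let $\OO_\pi$ be the nilpotent orbit of Jordan type $\pi$. We use three standard facts.
\begin{enumerate}
\item[(A1)] (Joseph; see \cite{Ja83,Br11}.) One has $\Ann L_0(\eta)=\Ann L_0(\eta')$ if and only if $P_0(\eta^c)=P_0(\eta'^c)$ for all $c$. The associated variety of this ideal is $\ov\OO_\pi$ with $\pi=\sum_c\sh P_0(\eta^c)$.
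\item[(A2)] If $J\subseteq J'$ are ideals of $U$ or $U_0$, with $J$ prime in the graded sense and $\dim\mc V(J')\ge\dim\mc V(J)$, then $J=J'$. Indeed, $\dim\mc V(J)$ is the Gelfand--Kirillov dimension of the quotient by $J$. This quotient is semiprime Noetherian, and each of its non-zero graded ideals contains a regular element.
\item[(A3)] Tensoring a $\g_\oa$-module with a finite-dimensional module does not enlarge the associated variety of its annihilator.
\end{enumerate}

\begin{lem}\label{lem:res}
Let $L_0(\eta)$ be a composition factor of $\Res L(\la)$. Then $\eta\in\la+\Z^n$, and
\[ \Des(\la)\subseteq\Des_0(\eta),\qquad \mc V(\Ann L_0(\eta))\subseteq\mc V(J(\la)). \]
If $L_0(\eta)$ is a submodule, both inclusions are equalities.
\end{lem}
\begin{proof}
The weights of $L(\la)$ lie in $\la+\Z^n$. Local nilpotence of $e_{i+1,i}$ passes to subquotients, and injectivity passes to submodules. The second inclusion is clear. If $L_0(\eta)$ is a submodule, then $\Res L(\la)$ is a quotient of $\Res\Ind L_0(\eta)\cong\Lambda(\g_\ob)\otimes L_0(\eta)$, and (A3) applies.
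\end{proof}

\section{Whittaker modules for queer Lie superalgebras}\label{sec:wh}

Fix a composition $\bm=(m_1,\dots,m_k)$ of $n$. Let $\mf p=\mf l\oplus\mf u$ be the standard parabolic subalgebra with $\mf l=\bigoplus_i\mf q(m_i)$, and let $\mf t$ be the center of $\mf l_\oa$. Let $\zeta$ be a character of $\mf n_\oa$ which is non-zero on exactly the simple root spaces of $\mf l_\oa$. Define
\[ \Lambda_\bm=\{\la\in\C^n\mid\la\text{ is $\bm$-free and each of its segments is sorted}\}. \]

\subsection{The Backelin functor}
The category $\mc N(\zeta)$ consists of the finitely generated $\g$-modules which are locally finite over $Z(\g_\oa)$ and on which $x-\zeta(x)$ is locally nilpotent for all $x\in\mf n_\oa$. Its objects have finite length and are locally finite over $\mf t$ \cite{MS97}. For $M\in\mc O$, let $\Gamma M$ be the submodule of the completion $\prod_\mu M_\mu$ formed by the vectors on which all $x-\zeta(x)$ act nilpotently.

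The same definitions apply to $\g_\oa$ and to Levi subalgebras containing $\mf l$ or $\mf l_\oa$. We write $\Gamma^{\mf k}$ for the functor of a Levi subalgebra $\mf k\supseteq\mf l$, and $\Gamma^0$ for that of $\mf l_\oa$. Everything in this section holds, with the same proofs, when $\g$ is replaced by a standard Levi subalgebra $\mf k\supseteq\mf l$.

The functor $\Gamma$ is exact and takes values in $\mc N(\zeta)$. It commutes with $\Res$, with $\Ind$ and with tensoring by finite-dimensional weight modules; see \cite{B97} and \cite[Section 3.1]{CC23}. Call $\eta$ \emph{$\bm$-antidominant} if $\eta_i-\eta_j\notin\Z_{>0}$ whenever $i<j$ lie in one segment. By \cite[Proposition 6.9]{B97} and \cite{MS97} we have the following.
\begin{enumerate}
\item[(B)] The module $\Gamma L_0(\eta)$ is simple if $\eta$ is $\bm$-antidominant, and zero otherwise. All simple Whittaker $\g_\oa$-modules for $\zeta$ arise in this way. Two of them are isomorphic exactly when their labels differ by permutations within segments.
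\end{enumerate}
If the segments of $\eta$ are sorted, then $\eta$ is $\bm$-antidominant if and only if it is $\bm$-free with respect to $\Des_0$. Each simple Whittaker $\g_\oa$-module has exactly one label of this kind.

For $M\in\mc O$ and $\tau\in\mf t^*$, the $\mf t$-weight space $M_\tau$ lies in the category $\mc O$ of $\mf l_\oa$.

\begin{lem}\label{lem:ind}
For $M\in\mc O$ we have $\Gamma M=\bigoplus_\tau\Gamma^0(M_\tau)$. If $\mf p'=\mf l'\oplus\mf u'$ is a parabolic subalgebra containing $\mf p$, then $\Gamma M^{\mf p'}(V)\cong M^{\mf p'}(\Gamma^{\mf l'}V)$ for every $V$ in the category $\mc O$ of $\mf l'$.
\end{lem}
\begin{proof}
Since $\mf t$ acts locally finitely on $\Gamma M$, each vector of $\Gamma M$ has finitely many components in the completions of the spaces $M_\tau$. These components lie in $\Gamma^0(M_\tau)$. Conversely, $\mf u$ acts nilpotently on the completion of $M_\tau$, so $\Gamma^0(M_\tau)\subseteq\Gamma M$.

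The subspace $\Gamma^{\mf l'}V$ of $\Gamma M^{\mf p'}(V)$ is killed by $\mf u'$. This gives a homomorphism $M^{\mf p'}(\Gamma^{\mf l'}V)\to\Gamma M^{\mf p'}(V)$. Each $\mf t$-weight space of $M^{\mf p'}(V)$ is a finite direct sum of $\mf l_\oa$-modules $U(\mf u'^-)_\sigma\otimes V_\tau$, with finite-dimensional first factor. As $\Gamma^0$ commutes with such tensor products, the homomorphism is bijective.
\end{proof}

The next proposition is what allows us to avoid any integrality assumption.

\begin{prop}\label{prop:sub}
Suppose that the weights of $M\in\mc O$ lie in one coset of $\Z^n$. Then every submodule of $\Gamma M$ has the form $\Gamma N$ for a submodule $N$ of $M$.
\end{prop}
\begin{proof}
We first prove the analogous statement for $\Gamma^0$ and an $\mf l_\oa$-module $X$ in category $\mc O$ with weights in one coset of $\Z^n$. We may assume that $X$ has a single generalized central character. By the condition on weights, $X$ then lies in a single block. Let $P$ be the projective cover of the antidominant simple module of this block.

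By Kostant \cite{Ko78}, the functor $\Wh_0$ of Whittaker vectors identifies the submodules of $\Gamma^0X$ with the $Z(\mf l_\oa)$-submodules of $\Wh_0\Gamma^0X$. The functor $\Wh_0\Gamma^0$ is exact. It sends the antidominant simple module to a line and kills the other simple modules of the block. So it is isomorphic to $\Hom(P,-)$, as observed in \cite{B97}.

By Soergel's Endomorphismensatz \cite{So90}, which holds for integral and non-integral blocks, the map $Z(\mf l_\oa)\to\End(P)$ is surjective. Thus a $Z(\mf l_\oa)$-submodule of $\Hom(P,X)$ is stable under $\End(P)$. Since $P$ is projective, it equals $\Hom(P,X')$, where $X'$ is the sum of the images of its elements. This proves the statement for $\mf l_\oa$.

Now let $Y\subseteq\Gamma M$ be a $\g$-submodule. By Lemma \ref{lem:ind} and the above, applied to each parity component, $Y=\bigoplus_\tau\Gamma^0(X_\tau)$ for graded $\mf l_\oa$-submodules $X_\tau\subseteq M_\tau$. Let $N$ be the $\g$-submodule generated by all the $X_\tau$. Clearly $Y\subseteq\Gamma N$.

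Each $\mf t$-weight space of $N$ has finite length over $\mf l_\oa$. So it is a finite sum of modules $FX_\tau$, where $F\subseteq U$ is finite dimensional, $\ad\mf l_\oa$-stable and $\mf t$-homogeneous. Applying the exact functor $\Gamma^0$ to the surjection $F\otimes X_\tau\to FX_\tau$ gives $\Gamma^0(FX_\tau)=F\,\Gamma^0(X_\tau)\subseteq Y$. Hence $\Gamma N\subseteq Y$.
\end{proof}

\subsection{Simple and standard Whittaker modules}
The following theorem extends \cite[Theorem 12]{CC25} to all weights.

\begin{thm}\label{thm:wh}
\begin{enumerate}
\item For every $\la\in\C^n$, the module $\Gamma L(\la)$ is simple or zero.
\item The modules $\Gamma L(\la)$ with $\la\in\Lambda_\bm$ form a complete list of pairwise non-isomorphic simple objects of $\mc N(\zeta)$.
\item For all $\la,\mu\in\Lambda_\bm$ we have
\[ [M^{\mf p}(\Gamma^{\mf l}L_{\mf l}(\la)):\Gamma L(\mu)]=[M^{\mf p}(\la):L(\mu)]. \]
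\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is immediate from Proposition \ref{prop:sub}.

Suppose that the segments of $\la$ are sorted. If $\la$ is $\bm$-free, a simple submodule of $\Res L(\la)$ survives $\Gamma$, by Lemma \ref{lem:res} and (B). If it is not, every composition factor of $\Res L(\la)$ is killed. So for such $\la$,
\begin{equation}\label{eq:nonzero}
\Gamma L(\la)\ne0\iff\la\in\Lambda_\bm .
\end{equation}

Let $S\in\mc N(\zeta)$ be simple. Then $\Res S$ contains some $\Gamma L_0(\eta)\neq0$, where $\eta$ has sorted segments. So $S$ is a quotient of $\Ind\Gamma L_0(\eta)\cong\Gamma\Ind L_0(\eta)$. By (1), $S\cong\Gamma L(\la)$ for some $\la\in\eta+\Z^n$, and $\la\in\Lambda_\bm$ by \eqref{eq:nonzero}.

Suppose that $\Gamma L(\la)\cong\Gamma L(\mu)$ with $\la,\mu\in\Lambda_\bm$. The label with sorted segments of a $\g_\oa$-composition factor of this module lies in both $\la+\Z^n$ and $\mu+\Z^n$. So Proposition \ref{prop:sub} applies to $M=L(\la)\oplus L(\mu)$, where we choose parities so that the isomorphism is even. Since $\Gamma M$ has infinitely many submodules, so has $M$. Therefore $\la=\mu$, which proves (2).

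The composition factors of $M^{\mf p}(\la)$ have highest weights in $\la+\Z^n$, so their segments are sorted. Part (3) now follows from Lemma \ref{lem:ind}, exactness, \eqref{eq:nonzero} and (2).
\end{proof}

\section{Primitive ideals}\label{sec:prim}

By Musson's theorem \cite{Mu92} (see also \cite{CM16}), the annihilator of every simple $U$-module has the form $J(\la)$. In this section we decide when two of these ideals coincide.

\subsection{Star actions and plactic relations}
The next two lemmas are known in substance; compare \cite{Ja83,Maz10,GG14,CM16}. We include short proofs.

\begin{lem}\label{lem:levi}
Suppose that $\la$ and $\mu$ differ only in an interval of $r$ positions, where they read $w$ and $w'$. If $J(w)\subseteq J(w')$ in $U(\mf q(r))$, then $J(\la)\subseteq J(\mu)$.
\end{lem}
\begin{proof}
Let $\mf l\oplus\mf u$ be the standard parabolic subalgebra whose Levi factor has this interval as one block and all other blocks of size one. Then $\Ann L_{\mf l}(\la)\subseteq\Ann L_{\mf l}(\mu)$. Let $\pr:U\to U(\mf l)$ be the projection along $\mf u^-U+U\mf u$. We have $L(\la)=L_{\mf l}(\la)\oplus\mf u^-L(\la)$, and for $v\in L_{\mf l}(\la)$ the first component of $uv$ is $\pr(u)v$. Since $L(\la)$ is simple, an ideal $J$ kills it if and only if $\pr(J)$ kills $L_{\mf l}(\la)$. The same holds for $\mu$, and the lemma follows.
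\end{proof}

\begin{lem}\label{lem:star}
If $i\notin\Des(\la)$, then $J(\la)\subseteq J(s_i*\la)$. If $\la_i-\la_{i+1}\notin\Z$, then equality holds.
\end{lem}
\begin{proof}
The second statement follows from the first, since $s_i*$ is an involution. By Lemma \ref{lem:levi} we may take $n=2$ and $\la=(a,b)$ with $a\not\succ b$. Put $\alpha=(1,-1)$, $s\la=(b,a)$ and $f=e_{21}$. The module $\Res L(\la)$ is filtered by Verma modules. Their set of highest weights is $\{\la,\la-\alpha\}$ if $a+b\ne0$, and $\{\la\}$ if $a+b=0$; see \cite{Pe86,Maz10}.

Localize $L(\la)$ at $f$ and twist by one of Mathieu's automorphisms \cite{Mat00}
\[ u\mapsto\sum_{j\ge0}\binom xj(\ad f)^j(u)f^{-j},\qquad x\in\C, \]
chosen so that the resulting module $D$ has weights $s\la+\Z\alpha$. The formula shows that $J(\la)$ kills $D$. The Casimir element of $\g_\oa$ is fixed by the twist and commutes with the bijection $f$. So it has the same eigenvalues on every weight space of $D$, namely those of the Verma modules above.

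It follows that $e_{12}$ has a kernel on $D_\mu$, for $\mu\in s\la+\Z\alpha$, exactly when $\mu$ belongs to
\[ \{\la,\ \la-\alpha,\ s\la-\alpha,\ s\la\}\ \text{ if }a+b\ne0,\qquad\{\la,\ s\la-\alpha\}\ \text{ if }a+b=0. \]
Since $a\not\succ b$, the highest such $\mu$ is $s_1*\la$. The element $\bar e_{12}$ commutes with $e_{12}$ and raises weights, so it kills the kernel of $e_{12}$ on this weight space. Thus $L(s_1*\la)$ is a subquotient of $D$.
\end{proof}

\begin{prop}\label{prop:knuth}
If $P(\la)=P(\mu)$, then $J(\la)=J(\mu)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:star} we may assume that both words are sorted. By Theorem \ref{thm:RS} and Lemma \ref{lem:levi}, it suffices to take $n=3$ and to let $\la,\mu$ be the two sides of one of (K1)--(K4). In each relation one side has descent set $\{1\}$ and the other has descent set $\{2\}$. By Lemma \ref{lem:res} and (A1), both ideals have associated variety $\ov\OO_{(2,1)}$.

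In (K1)--(K3) we have $\mu=s_j*\la$ for some $j$, and $j$ is a descent of only one of the two words. Lemma \ref{lem:star} gives an inclusion between the ideals, which is an equality by (A2).

Relation (K4) is not a single star move. Let $\la=(0,-1,1)$. We first find a weight $\kappa$ with $J(\kappa)=J(\la)$ and $\Des(\kappa)=\{2\}$, using the method of \cite{Mu92}. Let $X$ be a simple submodule of $\Res L(\la)$. Its label has descent set $\{1\}$. By (A1) there is a simple highest weight module $X'$ with the same annihilator whose label has descent set $\{2\}$.

The annihilator of $\Ind X$ is the largest ideal of $U$ inside $U\Ann X$. Hence $\Ann\Ind X'=\Ann\Ind X\subseteq J(\la)$. As $J(\la)$ is prime, it contains $J(\kappa)$ for some composition factor $L(\kappa)$ of $\Ind X'$. By (A3) and (A2), $J(\kappa)=J(\la)$. The element $e_{32}$ is locally nilpotent on $\Ind X'$, and $L(\kappa)$ is infinite dimensional. So $\Des(\kappa)=\{2\}$.

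To identify $\kappa$, induce the trivial module from the standard parabolic subalgebra with Levi factor $\mf q(2)\oplus\mf q(1)$. The highest non-zero weight of the induced module is $\la$, so $L(\la)$ is a composition factor. Over $\g_\oa$, the induced module is filtered by generalized Verma modules of highest weights $0$, $(0,-1,1)$ and $(-1,-1,2)$. All three have trivial central character. Therefore $J(\la)$ contains a power of the kernel of the trivial character of $Z(\g_\oa)$, and $\kappa$ is one of
\[ (0,0,0),\ (-1,1,0),\ (0,-1,1),\ (-2,1,1),\ (-1,-1,2),\ (-2,0,2). \]
Only $(-1,1,0)$ has descent set $\{2\}$.
\end{proof}

\subsection{Shapes and associated varieties}

\begin{prop}\label{prop:shape}
We have $\mc V(J(\la))=\ov\OO_{\sh(\la)}$. Moreover, $J(\la)$ determines the shape $\pi^c(\la)$ of each member of $P(\la)$.
\end{prop}
\begin{proof}
Write $\pi^c=\pi^c(\la)$. By (T1) and (T2) there are sorted words $\la_{\rm row}$ and $\la_{\rm col}$ with multitableau $P(\la)$ such that each $\la_{\rm row}^c$ is $\pi^c$-free and each $\la_{\rm col}^c$ is $(\pi^c)^t$-finite. By Proposition \ref{prop:knuth}, both have annihilator $J(\la)$.

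Let $L_0(\eta)$ be a submodule of $\Res L(\la_{\rm row})$, and let $L_0(\eta')$ be a composition factor of $\Res L(\la_{\rm col})$. Lemma \ref{lem:res}, (T1) and (T2) give
\begin{equation}\label{eq:sandwich}
\sh P_0(\eta'^c)\le\pi^c\le\sh P_0(\eta^c)\qquad\text{for all }c.
\end{equation}
If $L_0(\eta')$ is a submodule, then both $\g_\oa$-modules have annihilators with variety $\mc V(J(\la))$. By (A1), the outer terms of \eqref{eq:sandwich} then have the same sum over $c$. This forces equality throughout and proves the first claim.

Suppose that $J(\la)=J(\mu)$. The prime ideal $\Ann L_0(\eta)$ contains $J(\mu)\cap U_0$. So it contains $\Ann L_0(\eta'')$ for some composition factor $L_0(\eta'')$ of $\Res L(\mu_{\rm col})$. The two annihilators are equal by Lemma \ref{lem:res} and (A2). By (A1) and \eqref{eq:sandwich} for $\mu$,
\[ \pi^c(\la)=\sh P_0(\eta^c)=\sh P_0(\eta''^c)\le\pi^c(\mu). \]
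By symmetry, $\pi^c(\la)=\pi^c(\mu)$.
\end{proof}

\subsection{Harish-Chandra bimodules}
We separate different multitableaux by means of $(U,U_0)$-bimodules, which were used for primitive ideals of Lie superalgebras in \cite{Co16}. The point here is to choose the right-hand central character as singular as the shape allows.

Fix partitions $\pi^c$ of total size $n$, and put $\pi=\sum_c\pi^c$. Choose a sorted word $\nu$ such that each $\nu^c$ is weakly decreasing and its blocks of equal letters have lengths $\pi^c_1,\pi^c_2,\dots$. Then $\nu$ is dominant, and $I=\Ann L_0(\nu)$ is the unique maximal ideal of $U_0$ with the central character $\chi_\nu$ of $L_0(\nu)$. The shape of $P_0(\nu^c)$ is $\pi^c$, so $\mc V(I)=\ov\OO_\pi$. Put $A=U_0/I$.

Let $\mc H$ be the category of finitely generated $U_0$-bimodules with right central character $\chi_\nu$ whose adjoint action integrates to $GL(n)$. For a module $M$ in category $\mc O$ with weights in $\nu+\Z^n$, let $\mc B(M)$ be the $\ad\g_\oa$-finite part of $\Hom_\C(M_0(\nu),M)$. We use the following theorem of Bernstein and Gelfand \cite[Theorem 5.9]{BG80}; see also \cite[Chapter 6]{Ja83}.
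\begin{enumerate}
\item[(H1)] The functor $\mc B$ is exact with values in $\mc H$. For $C\in\mc H$, the natural map $C\to\mc B(C\otimes_{U_0}M_0(\nu))$ is an isomorphism.
\item[(H2)] The bimodule $\mc B(L_0(\eta))$ is non-zero if and only if each $\eta^c$ is $\pi^c$-free with respect to $\Des_0$. The non-zero ones are the simple objects of $\mc H$, and the left annihilator of $\mc B(L_0(\eta))$ is then $\Ann L_0(\eta)$.
\end{enumerate}
By (H2), (A1) and the uniqueness in (T1), $\mc H$ has only one simple object with left annihilator $I$. This object is $A$.

For a $\g$-module $M$, the space $\mc B(M)$ is a $(U,U_0)$-bimodule. Let $R$ be the set of sorted words $\la$ such that each $\la^c$ is $\pi^c$-free and $P(\la^c)$ has shape $\pi^c$. Note that $R\subseteq\nu+\Z^n$.

\begin{lem}\label{lem:bimod}
For $\la\in R$, the $(U,U_0)$-bimodule $B_\la=\mc B(L(\la))$ is simple, has left annihilator $J(\la)$, and satisfies $B_\la I=0$. Distinct elements of $R$ give non-isomorphic bimodules.
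\end{lem}
\begin{proof}
By Lemma \ref{lem:res} and (H2), $B_\la\ne0$. If $C\subseteq B_\la$ is a non-zero sub-bimodule, the evaluation map $C\otimes_{U_0}M_0(\nu)\to L(\la)$ is a non-zero $\g$-homomorphism, hence surjective. Applying $\mc B$ and (H1) gives $C=B_\la$. The surjectivity also shows that the left annihilator is $J(\la)$.

Let $C$ be a simple $U_0$-sub-bimodule of $B_\la$. The associated varieties of its left and right annihilators have the same dimension \cite[Chapter 10]{Ja83}. This dimension is at most $\dim\OO_\pi$ by Proposition \ref{prop:shape}. The right annihilator is prime and contained in $I$, so it equals $I$ by (A2). Since $B_\la=UC$, we get $B_\la I=0$.

If $B_\la\cong B_\mu$ and $\la\ne\mu$, then $B_\la\otimes_{U_0}M_0(\nu)$ maps onto $L(\la)\oplus L(\mu)$. By (H1), the simple bimodule $B_\la$ then maps onto $B_\la\oplus B_\mu$, which is impossible.
\end{proof}

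\subsection{Classification of primitive ideals}

\begin{thm}\label{thm:prim}
For $\la,\mu\in\C^n$ we have $J(\la)=J(\mu)$ if and only if $P(\la)=P(\mu)$. Thus the primitive ideals of $U(\mf q(n))$ are in bijection with multitableaux. The associated variety of $J(\la)$ is $\ov\OO_{\sh(\la)}$.
\end{thm}
\begin{proof}
In view of Propositions \ref{prop:knuth} and \ref{prop:shape}, it remains to show that $J(\la)=J(\mu)=J$ implies $P(\la)=P(\mu)$. The two multitableaux have the same shapes $\pi^c$. Replacing $\la,\mu$ by $\la_{\rm row},\mu_{\rm row}$, we may assume that $\la,\mu\in R$. We shall prove that $\la=\mu$.

The first step is an argument of Vogan \cite{Vo80}. For a bimodule $B$ and a finite-dimensional graded $GL(n)$-module $F$, make $B\otimes F$ a bimodule by
\[ u(b\otimes v)=ub\otimes v,\qquad(b\otimes v)x=bx\otimes v-b\otimes xv\qquad(x\in\g_\oa). \]
Choose a finite-dimensional graded $\ad\g_\oa$-stable subspace $F_1$ that generates $B_\la$ as a right module. Let $(b_i)$ be a homogeneous basis of $F_1$, with dual basis $(b_i^*)$. The map $u\mapsto\sum_iub_i\otimes b_i^*$ embeds $U/J$ in $B_\la\otimes F_1^*$ as a $(U,U_0)$-bimodule. Next choose a non-zero finite-dimensional graded $\ad\g_\oa$-stable subspace $F_2\subseteq B_\mu$. Multiplication maps $(U/J)\otimes F_2$ onto $B_\mu$. Hence, with $F=F_1^*\otimes F_2$, the bimodule $B_\mu$ is a subquotient of
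\[ B_\la\otimes F\cong B_\la\otimes_A(A\otimes F). \]

Let $C$ be the summand of $A\otimes F$ with generalized right central character $\chi_\nu$. Then $B_\mu$ is a subquotient of $B_\la\otimes_AC$. The bimodule $C$ has finite length. Its composition factors lie in $\mc H$ and have left annihilator $I$, so they are all isomorphic to $A$. A composition series of $C$ therefore splits as a filtration of left $A$-modules. It follows that $B_\la\otimes_AC$ has a filtration whose subquotients are all isomorphic to $B_\la$. Thus $B_\mu\cong B_\la$, and $\la=\mu$ by Lemma \ref{lem:bimod}.
\end{proof}

Together with Lemma \ref{lem:star}, the theorem shows that $P(\la)$ may be computed by sorting $\la$ along any sequence of star moves between letters of different cosets.

\section{Finite $W$-superalgebras}\label{sec:W}

\subsection{Category $\mc O$ and Whittaker modules}
We return to the notation of Section \ref{sec:wh}. Let $\pi$ be the partition obtained by rearranging $\bm$. Let $E\in\mf l_\ob$ be principal nilpotent in $\mf l$, so that it has Jordan type $\pi$, and let $e\in\g_\oa$ be given by the same matrix. We arrange that $\chi=(E|\,\cdot\,)$, defined by the odd trace form, restricts to $\zeta$ on $\mf n_\oa$. Let $\theta\in\mf t$ be an integral element with centralizer $\mf l$ whose positive eigenspaces span $\mf u$. Up to conjugacy, this is the setting of \cite[Section 4.7]{CC25}, and every odd nilpotent element occurs. For a subalgebra $\mf a\subseteq\mf n$, put $\mf a_\chi=\{x-\chi(x)\mid x\in\mf a\}$.

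The superalgebra $\mc W=U(\g,E)$ contains $\mf t$ and is graded by $\ad\theta$. The quotient $\mc W_{\ge0}/(\mc W_{\ge0}\cap\mc W\mc W_{>0})$ is identified with $U(\mf l,E)$. For a $U(\mf l,E)$-module $V$, put $\mc M(V)=\mc W\otimes_{\mc W_{\ge0}}V$. This is a \emph{Verma module} when $V$ is simple. The category $\widetilde{\mc O}(\theta,E)$ consists of the finitely generated $\mc W$-modules in which each vector is killed by $\mc W_i$ for all large $i$. Its full subcategory $\mc O(\theta,E)$ is defined by the condition $\dim M^{\mc W_{>0}}<\infty$.

Let $\widetilde{\mf{Wh}}$ be the category of finitely generated $\g$-modules on which $\mf n_\chi$ acts locally nilpotently. We quote the following from \cite[Lemmas 16 and 24, Theorems 23 and 25]{CC25}.
\begin{enumerate}
\item[(W1)] The functor $\Wh$ of $(\mf l\cap\mf n)_\chi$-invariants is an equivalence from $\mf l$-modules on which $(\mf l\cap\mf n)_\chi$ is locally nilpotent to $U(\mf l,E)$-modules. Simple $U(\mf l,E)$-modules are finite dimensional and correspond to the simple Whittaker modules of $\mf l$.
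\item[(W2)] There is an equivalence $\mc K:\widetilde{\mf{Wh}}\to\widetilde{\mc O}(\theta,E)$ with $\mc K(M)^{\mc W_{>0}}\cong M^{\mf n_\chi}$ and $\mc K(M^{\mf p}(V))\cong\mc M(\Wh V)$.
\item[(W3)] A module $M\in\widetilde{\mf{Wh}}$ lies in $\mc N(\zeta)$ if and only if it has finite length, if and only if $\dim M^{(\mf n_\oa)_\chi}<\infty$.
\end{enumerate}

The module $\mc K(M)$ is constructed as a subspace of $M$, by means of an isomorphism of completed algebras that is equivariant for the torus with Lie algebra $\mf t$. So for $M\in\mc N(\zeta)$ it inherits the grading of $M$ by generalized $\mf t$-weights, compatibly with the $\ad\mf t$-grading of $\mc W$. We take formal characters with respect to this grading. The PBW theorem $\operatorname{gr}\mc W\cong S(\g^E)$ \cite{Zh14} gives, as in \cite[Theorem 4.5]{BGK08},
\begin{equation}\label{eq:verma}
\ch\mc K(M^{\mf p}(V))=\dim(\Wh V)\;e^\tau\,\ch S\big((\mf u^-)^E\big)
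\end{equation}
for a simple Whittaker $\mf l$-module $V$ of $\mf t$-weight $\tau$. Here $S$ denotes the symmetric superalgebra.

Let $\mc K_0$ be Losev's equivalence for $(\g_\oa,e)$ \cite[Theorem 4.1]{Los12}. It satisfies the analogue of \eqref{eq:verma}. For a simple Whittaker $\g_\oa$-module $X$, that theorem and \cite[Theorem 1.2.2]{Los10} give
\begin{equation}\label{eq:losev}
\mc V(\Ann X)\supseteq\ov\OO_\pi,\quad\text{with equality if and only if }\dim\mc K_0(X)<\infty .
\end{equation}

\subsection{Finite-dimensionality}
Put $\mf a=\mf l\cap\mf n$ and $d=\dim\mf a_\ob$.

\begin{prop}\label{prop:char}
For every $M\in\mc N(\zeta)$,
\[ 2^d\,\ch\Lambda(\mf u^-_\ob)\cdot\ch\mc K(M)=\ch\Lambda\big((\mf u^-)^E_\ob\big)\cdot\ch\mc K_0(\Res M). \]
In particular, $\mc K(M)$ is finite dimensional if and only if $\mc K_0(\Res M)$ is.
\end{prop}
\begin{proof}
First let $M=M^{\mf p}(V)$, with $V$ simple of $\mf t$-weight $\tau$. The module $U(\mf l)\otimes_{U(\mf a_\oa)}\C_\chi$ has a filtration by $2^d$ copies of $U(\mf l)\otimes_{U(\mf a)}\C_\chi$. The latter is projective in the category of (W1), so the filtration splits. Taking homomorphisms into $V$ gives $\dim\Wh_0V=2^d\dim\Wh V$.

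The module $\Res M$ is filtered by the modules $U_0\otimes_{U(\mf p_\oa)}(F\otimes V)$, where $F$ runs over the $\mf p_\oa$-composition factors of $\Lambda(\g_\ob/\mf p_\ob)$. By \cite[Theorem 4.6]{Ko78}, $\dim\Wh_0(F\otimes V)=\dim F\cdot\dim\Wh_0V$. Hence
\[ \ch\mc K_0(\Res M)=2^d\dim(\Wh V)\;e^\tau\,\ch\Lambda(\mf u^-_\ob)\,\ch S\big((\mf u_\oa^-)^e\big). \]
Since $(\mf u^-)^E_\oa=(\mf u_\oa^-)^e$, comparison with \eqref{eq:verma} proves the identity for this $M$.

In general, let $\delta(M)$ be the difference of the two sides. It is additive in $M$, and has no terms above the top $\theta$-degree of $M$. By Theorem \ref{thm:wh} and Lemma \ref{lem:ind}, a simple object $S$ is a quotient of some $M^{\mf p}(V)$ with $V$ simple. So $-\delta(S)$ is a finite sum of terms $\delta(S')$, where each $S'$ is simple and its top $\theta$-degree is smaller by at least one. Iterating gives $\delta(S)=0$.

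The last assertion holds because the factors multiplying the two characters are non-zero finite sums with positive coefficients.
\end{proof}

\begin{lem}\label{lem:count}
Every multitableau of shape $\pi$ equals $P(\la)$ for exactly one $\la\in\Lambda_\bm$.
\end{lem}
\begin{proof}
Let $a,b$ lie in one coset and $z$ in another. Two star moves take $(a,b,z)$ to a word $(z',a',b')$, where
\[ (a',b')=\begin{cases}(a+1,b+1)&\text{if }z=-b,\ a=b+1,\\(a,b+1)&\text{if }z=-b,\ a\ne b+1,\\(a+1,b)&\text{if }z=-a,\ a\ne b,\\(a,b)&\text{otherwise.}\end{cases} \]
In the first three cases $a$ and $b$ are not integers. In every case, $a\succ b$ if and only if $a'\succ b'$.

Now consider two adjacent runs of letters, each within one coset, the two cosets being different. We can interchange them by passing the letters of either run one at a time across the other. The two procedures differ only in the order of commuting moves, so they give the same result. By the computation above, the descents inside both runs are preserved.

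Consider the words $\la\in\Lambda_\bm$ whose $i$th segment has $m_i^c$ letters in the coset $c$, and put $\bm^c=(m^c_1,\dots,m^c_k)$. Interchanging runs maps these words bijectively onto the sorted words $\mu$ such that each $\mu^c$ is $\bm^c$-free. This bijection preserves $P$. By (T1), the number of $\la\in\Lambda_\bm$ with a given multitableau of shapes $(\pi^c)$ is therefore
\[ \sum_{\sum_c\bm^c=\bm}\ \prod_cK_{\pi^c\bm^c}. \]
If $\sum_c\pi^c=\pi$, this is the multiplicity of the extremal weight $\bm$ in the tensor product of the simple $\mf{gl}(k)$-modules of highest weights $\pi^c$. That multiplicity is $1$.
\end{proof}

\subsection{The main theorem}
For $\la\in\Lambda_\bm$, define
\[ \mc M(\la)=\mc M(\Wh\Gamma^{\mf l}L_{\mf l}(\la)),\qquad\mc L(\la)=\mc K(\Gamma L(\la)). \]
By (W2) and Lemma \ref{lem:ind}, $\mc M(\la)\cong\mc K(\Gamma M^{\mf p}(\la))$, and $\mc L(\la)$ is its simple quotient. The sets $\Lambda(\nu)$ of \cite{CC25} are contained in $\Lambda_\bm$. They consist of words each of whose segments lies in a single coset.

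\begin{thm}\label{thm:main}
Let $E\in\mf q(n)_\ob$ be nilpotent of Jordan type $\pi$, and let $\theta$ be as above.
\begin{enumerate}
\item The functor $\mc K$ restricts to an equivalence $\mc N(\zeta)\cong\mc O(\theta,E)$. In particular, every object of $\mc O(\theta,E)$ has finite length.
\item As $\la$ runs over $\Lambda_\bm$, the modules $\mc L(\la)$ and $\mc M(\la)$ run without repetition over all simple objects and all Verma modules of $\mc O(\theta,E)$, respectively.
\item For all $\la,\mu\in\Lambda_\bm$ we have $[\mc M(\la):\mc L(\mu)]=[M^{\mf p}(\la):L(\mu)]$.
\item The module $\mc L(\la)$ is finite dimensional if and only if $\sh(\la)=\pi$.
\item The assignments $\mc L(\la)\mapsto P(\la)\mapsto J(\la)$ are bijections between the finite-dimensional simple $U(\mf q(n),E)$-modules up to parity, the multitableaux of shape $\pi$, and the primitive ideals of $U(\mf q(n))$ with associated variety $\ov\OO_\pi$.
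\end{enumerate}
\end{thm}
\begin{proof}
(1) By (W2) and (W3), we must show that $\dim M^{\mf n_\chi}<\infty$ implies $\dim M^{(\mf n_\oa)_\chi}<\infty$ for $M\in\widetilde{\mf{Wh}}$; the converse is trivial. Choose a linear projection $p:M\to M^{\mf n_\chi}$. Let $y_1,\dots,y_r$ be the PBW monomials in a basis of $\mf n_\ob$. For $0\ne v\in M^{(\mf n_\oa)_\chi}$, the module $U(\mf n)v$ is spanned by the vectors $y_jv$. By local nilpotence it contains a non-zero element of $M^{\mf n_\chi}$. So $v\mapsto(p(y_jv))_j$ embeds $M^{(\mf n_\oa)_\chi}$ in $(M^{\mf n_\chi})^{\oplus r}$.

(2) and (3) follow from (1), (W1) and Theorem \ref{thm:wh}, applied to both $\g$ and $\mf l$.

(4) We first note that $\Ann\Gamma X=\Ann X$ if $X=L_0(\eta)$ and $\Gamma X\ne0$. The inclusion $\supseteq$ is clear. Conversely, let $F$ be a finite-dimensional $\ad\g_\oa$-stable subspace of $\Ann\Gamma X$. Then $\Gamma(FX)=F\,\Gamma X=0$, so the submodule $FX$ of $X$ is zero.

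The composition factors of $\Res\Gamma L(\la)$ are the non-zero modules $\Gamma X$, where $X$ is a composition factor of $\Res L(\la)$. For these $X$, Lemma \ref{lem:res} and \eqref{eq:losev} give
\[ \ov\OO_\pi\subseteq\mc V(\Ann X)\subseteq\mc V(J(\la)). \]
A simple submodule $X$ of $\Res L(\la)$ is among them, and for it the second inclusion is an equality. By \eqref{eq:losev}, $\mc K_0(\Res\Gamma L(\la))$ is therefore finite dimensional if and only if $\mc V(J(\la))=\ov\OO_\pi$. Now apply Propositions \ref{prop:char} and \ref{prop:shape}.

(5) Every finite-dimensional $\mc W$-module lies in $\mc O(\theta,E)$, since $\theta\in\mc W$. So the claim follows from (2), (4), Lemma \ref{lem:count} and Theorem \ref{thm:prim}.
\end{proof}

\begin{ex}
If $E=0$, part (4) says that $\la_1\succ\dots\succ\la_n$, which is Penkov's criterion. If $E$ is principal, every $\la\in\Lambda_{(n)}$ has shape $(n)$, so all $\mc L(\la)$ are finite dimensional, in agreement with \cite{PS21}. For $n=3$ and $\bm=(2,1)$, the module $\mc L(\la)$ is finite dimensional exactly when $2\in\Des(\la)$, or when $\la_1-\la_2\notin\Z$ and $2\in\Des(s_1*\la)$.
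\end{ex}

\subsection{Arbitrary cocharacters}
Finally, let $\theta'\in\mf t$ be any integral element. After renumbering the Jordan blocks of $E$, we may assume that it defines a parabolic subalgebra $\mf p'=\mf l'\oplus\mf u'$ containing $\mf p$. Let $\mc W'_i$ be the $\ad\theta'$-eigenspaces of $\mc W$. The Verma modules for $\theta'$ are the modules $\mc M'(V)=\mc W\otimes_{\mc W'_{\ge0}}V$, where $V$ is a finite-dimensional simple $\mc W'_{\ge0}$-module killed by $\mc W'_{\ge0}\cap\mc W\mc W'_{>0}$.

\begin{cor}\label{cor:theta}
The module $\mc M'(V)$ lies in $\mc O(\theta,E)$. If $\mc L(\la)$ is its simple quotient, then $\mc M'(V)\cong\mc K(\Gamma M^{\mf p'}(\la))$, and
\[ [\mc M'(V):\mc L(\mu)]=[M^{\mf p'}(\la):L(\mu)]\qquad\text{for all }\mu\in\Lambda_\bm . \]
\end{cor}
\begin{proof}
The PBW generators of $\mc W$ of positive $\theta$-degree have non-negative $\theta'$-degree. So they kill a generalized $\theta$-eigenspace of $V$ whose eigenvalue has maximal real part. This eigenspace contains a simple $U(\mf l,E)$-module, which generates $V$. Hence $\mc M'(V)$ is a quotient of some $\mc M(\la)$.

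Let $N$ be the maximal submodule of $\mc M(\la)$. Write $(\cdot)^{\rm top}$ for the part of $\theta'$-degree $\la(\theta')$, which is the highest $\theta'$-degree of $\mc M(\la)$. Since $V$ is simple, $V\cong\mc M(\la)^{\rm top}/N^{\rm top}$. The universal property of $\mc M'(V)$ then gives $\mc M'(V)\cong\mc M(\la)/\mc WN^{\rm top}$. The submodule $\mc WN^{\rm top}$ is the smallest submodule $N'\subseteq N$ such that $N/N'$ has no composition factor $\mc L(\mu)$ with $\mu(\theta')=\la(\theta')$.

By Lemma \ref{lem:ind}, $\Gamma M^{\mf p'}(\la)\cong M^{\mf p'}(\Gamma^{\mf l'}L_{\mf l'}(\la))$, and the inducing module is simple by Theorem \ref{thm:wh} for $\mf l'$. The same reasoning therefore describes $\Gamma M^{\mf p'}(\la)$ as the quotient of $\Gamma M^{\mf p}(\la)$ by the smallest submodule with the corresponding property. The equivalence $\mc K$ matches the two descriptions. The multiplicity formula follows as in Theorem \ref{thm:wh}(3).
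\end{proof}

\begin{thebibliography}{BGK08}

\bibitem[B97]{B97} E.~Backelin, \emph{Representation of the category $\mc O$ in Whittaker categories}, Int. Math. Res. Not. (1997), 153--172.

\bibitem[BG80]{BG80} J.~Bernstein and S.~Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. \textbf{41} (1980), 245--285.

\bibitem[Br11]{Br11} J.~Brundan, \emph{M\oe glin's theorem and Goldie rank polynomials in Cartan type A}, Compos. Math. \textbf{147} (2011).

\bibitem[BD17]{BD17} J.~Brundan and N.~Davidson, \emph{Type A blocks of super category $\mc O$}, J. Algebra \textbf{473} (2017).

\bibitem[BD19]{BD19} J.~Brundan and N.~Davidson, \emph{Type C blocks of super category $\mc O$}, Math. Z. \textbf{293} (2019).

\bibitem[BGK08]{BGK08} J.~Brundan, S.~Goodwin and A.~Kleshchev, \emph{Highest weight theory for finite $W$-algebras}, Int. Math. Res. Not. (2008).

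\bibitem[BK08]{BK08} J.~Brundan and A.~Kleshchev, \emph{Representations of shifted Yangians and finite $W$-algebras}, Mem. Amer. Math. Soc. \textbf{196} (2008).

\bibitem[Ch16]{Ch16} C.-W.~Chen, \emph{Reduction method for representations of queer Lie superalgebras}, J. Math. Phys. \textbf{57} (2016).

\bibitem[CC23]{CC23} C.-W.~Chen and S.-J.~Cheng, \emph{Whittaker categories of quasi-reductive Lie superalgebras and principal finite $W$-superalgebras}, arXiv:2305.05550.

\bibitem[CC25]{CC25} C.-W.~Chen and S.-J.~Cheng, \emph{Whittaker modules and representations of finite $W$-algebras of queer Lie superalgebras}, arXiv:2512.24030.

\bibitem[CW26]{CW26} S.-J.~Cheng and W.~Wang, \emph{Simple character formulas for finite $W$-superalgebras of type $A$}, arXiv:2603.01373.

\bibitem[Co16]{Co16} K.~Coulembier, \emph{The primitive spectrum of a basic classical Lie superalgebra}, Comm. Math. Phys. \textbf{348} (2016).

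\bibitem[CM16]{CM16} K.~Coulembier and V.~Mazorchuk, \emph{Primitive ideals, twisting functors and star actions for classical Lie superalgebras}, J. Reine Angew. Math. \textbf{718} (2016); arXiv:1401.3231.

\bibitem[GG14]{GG14} M.~Gorelik and D.~Grantcharov, \emph{Bounded highest weight modules over $\mf q(n)$}, Int. Math. Res. Not. (2014).

\bibitem[Ja83]{Ja83} J.~C.~Jantzen, \emph{Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.

\bibitem[Ji26]{Ji26} J.~Jiang, \emph{Gelfand--Kirillov dimensions of highest weight modules for basic classical Lie superalgebras}, arXiv:2606.11551.

\bibitem[Ko78]{Ko78} B.~Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. \textbf{48} (1978), 101--184.

\bibitem[Le02]{Le02} C.~Lecouvey, \emph{Schensted-type correspondence, plactic monoid, and jeu de taquin for type $C_n$}, J. Algebra \textbf{247} (2002), 295--331.

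\bibitem[Le03]{Le03} C.~Lecouvey, \emph{Schensted-type correspondences and plactic monoids for types $B_n$ and $D_n$}, J. Algebraic Combin. \textbf{18} (2003), 99--133.

\bibitem[Le09]{Le09} C.~Lecouvey, \emph{Crystal bases and combinatorics of infinite rank quantum groups}, Trans. Amer. Math. Soc. \textbf{361} (2009); arXiv:math/0604636.

\bibitem[Los10]{Los10} I.~Losev, \emph{Quantized symplectic actions and $W$-algebras}, J. Amer. Math. Soc. \textbf{23} (2010), 35--59.

\bibitem[Los12]{Los12} I.~Losev, \emph{On the structure of the category $\mc O$ for $W$-algebras}, S\'emin. Congr. \textbf{24} (2012); arXiv:0812.1584.

\bibitem[LP26]{LP26} K.~Lu and Y.-N.~Peng, \emph{Representations of shifted super Yangians and finite $W$-superalgebras of type A}, arXiv:2603.07541.

\bibitem[Mat00]{Mat00} O.~Mathieu, \emph{Classification of irreducible weight modules}, Ann. Inst. Fourier \textbf{50} (2000), 537--592.

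\bibitem[Maz10]{Maz10} V.~Mazorchuk, \emph{Classification of simple $\mf q_2$-supermodules}, Tohoku Math. J. \textbf{62} (2010).

\bibitem[MS97]{MS97} D.~Mili\v ci\'c and W.~Soergel, \emph{The composition series of modules induced from Whittaker modules}, Comment. Math. Helv. \textbf{72} (1997), 503--520.

\bibitem[Mu92]{Mu92} I.~Musson, \emph{A classification of primitive ideals in the enveloping algebra of a classical simple Lie superalgebra}, Adv. Math. \textbf{91} (1992), 252--268.

\bibitem[Pe86]{Pe86} I.~Penkov, \emph{Characters of typical irreducible finite-dimensional $\mf q(n)$-modules}, Funct. Anal. Appl. \textbf{20} (1986), 30--37.

\bibitem[PS21]{PS21} E.~Poletaeva and V.~Serganova, \emph{Representations of principal $W$-algebra for the superalgebra $Q(n)$ and the super Yangian $YQ(1)$}, J. Algebra \textbf{570} (2021); arXiv:1903.05272.

\bibitem[So90]{So90} W.~Soergel, \emph{Kategorie $\mc O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3} (1990), 421--445.

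\bibitem[Vo80]{Vo80} D.~Vogan, \emph{Ordering of the primitive spectrum of a semisimple Lie algebra}, Math. Ann. \textbf{248} (1980), 195--203.

\bibitem[X21]{X21} H.~Xiao, \emph{On finite dimensional representations of finite $W$-superalgebras}, arXiv:2101.07345.

\bibitem[Zh14]{Zh14} L.~Zhao, \emph{Finite $W$-superalgebras for queer Lie superalgebras}, J. Pure Appl. Algebra \textbf{218} (2014).

\end{thebibliography}

\end{document}
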